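\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\brac}[1]{\left(#1\right)}
\newcommand{\scalar}[1]{\left\langle #1 \right\rangle}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}[1]{\textnormal{Vol}(#1)}
\newcommand{\vr}{\textnormal{vr}}
\newcommand{\ovr}{\textnormal{ovr}}
\newcommand{\tr}{\textnormal{tr}}
\newcommand{\Id}{\textnormal{Id}}

\begin{document}

\title{Isotropic Measures, Cotype 2 and the Volume Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

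\begin{abstract}
We determine how large the volume-ratio of a normed space can be in
terms of its cotype-2 constant. Every finite-dimensional normed space
$X$ satisfies $\vr(X) \leq 140\, C_2(X) \sqrt{\log (3 C_2(X))}$, which
improves the 1986 estimate of Milman and Pisier. An explicit family of
spaces shows that this order is optimal, even for the Rademacher
cotype-2 constant, so the logarithmic factor cannot be removed. We
obtain the same sharp order for the distance to Euclidean space of the
best subspace of half the dimension. The proof uses a position of the
unit ball in which a measure on contact points and a log-concave measure
on the body have the same covariance.
\end{abstract}

\maketitle

\section{Introduction}

This note establishes the optimal form of the inequality between
volume-ratio and cotype 2.

Let $X$ be an $n$-dimensional normed space with unit ball $K$. Its
volume-ratio is
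\[
\vr(X) = \vr(K) = \min \set{ \brac{\frac{\Vol{K}}{\Vol{\E}}}^{1/n}
\; ; \; \E \subset K \text{ is an ellipsoid} } .
\]
It lies between $1$ and $\sqrt{n}$ by John's theorem. The parameter
arose in the study of Kashin's decomposition of $\ell_1^n$, where it was
found that a bounded volume-ratio forces the existence of large
Euclidean subspaces (\cite{ST}). Cotype 2 has a similar effect
(\cite{FLM}), and Bourgain and V. Milman proved in \cite{BM} that the
cotype-2 constant $C_2(X)$ controls $\vr(X)$, whatever the dimension.
Their estimate was sharpened in \cite{MP} (see also
\cite[Chapter 10]{Pisier}):

\medskip
\noindent\textbf{Theorem (Milman and Pisier).}
\begin{equation} \label{eq:MP}
\vr(X) \leq C \, C_2(X) \log (3 C_2(X)) .
\end{equation}

\medskip
To the best of our knowledge, (\ref{eq:MP}) has remained the best
general bound, and it was not known whether the logarithm may be
dropped. There are two versions of the cotype-2 constant, the Gaussian
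one $C_2(X)$ and the Rademacher one $C_2^r(X) \geq C_2(X)$, and the
linear bound $\vr(X) \leq C \, C_2^r(X)$ is consistent with the obvious
test case. Indeed, although $C_2(\ell_\infty^n) \simeq \sqrt{n/\log n}$,
both $\vr(\ell_\infty^n)$ and $C_2^r(\ell_\infty^n)$ are of order
$\sqrt{n}$.

We show that the truth lies strictly between (\ref{eq:MP}) and the
linear bound, and that it is the same for both constants.

\medskip
\noindent\textbf{Theorem 1.} \emph{For any finite-dimensional normed
space $X$:}
\[
\vr(X) \leq 140 \, C_2(X) \sqrt{\log (3 C_2(X))} .
\]

\medskip
\noindent\textbf{Theorem 1'.} \emph{With a larger universal constant in
place of $140$, Theorem 1 remains true when $C_2(X)$ is replaced by the
weak cotype-2 constant $wC_2(X)$.}

\medskip
\noindent\textbf{Theorem 2.} \emph{For any $n$-dimensional normed space
$X$ and $\delta \in (0,1)$, there is a subspace $E \subset X$ with
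$\dim E \geq (1-\delta) n$ whose Banach--Mazur distance from Euclidean
space satisfies:}
\[
d_E \leq \frac{C}{\delta} \, C_2(X) \sqrt{\log (3 C_2(X) / \delta)} .
\]

\medskip
\noindent For fixed $\delta$, the bound on $d_E$ previously known to us
is of order $C_2(X) \log (3 C_2(X))$ (see \cite{VMilman}, \cite{PT},
\cite{MP}). The improvement in Theorem 2 concerns the cotype constant
only; the earlier estimates have a better dependence on $\delta$.

\medskip
\noindent\textbf{Theorem 3.} \emph{For any $n \geq 1$ and
$\Lambda \geq 1$, there is an $n$-dimensional normed space $X$ with
$C_2^r(X) \leq \Lambda$, such that every subspace $E \subset X$ with
$\dim E \geq n/2$, and in particular $X$ itself, satisfies:}
\[
d_E \geq \vr(E) \geq c \min \brac{ \sqrt{n} ,
\Lambda \sqrt{\log (3 \Lambda)} } .
\]

\medskip
Together with John's theorem, these results settle both extremal
problems in the entire range of parameters:

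\medskip
\noindent\textbf{Extremal Corollary.} \emph{Let $X$ range over all
$n$-dimensional normed spaces whose cotype-2 constant (Gaussian or
Rademacher) is at most $\Lambda$. Then:}
\[
\sup_X \vr(X) \; \simeq \; \sup_X \inf_{\dim E \geq n/2} d_E
\; \simeq \; \min \brac{ \sqrt{n} , \Lambda \sqrt{\log (3 \Lambda)} } .
\]

\medskip
Our starting point is an idea of E. Milman from
\cite[Section 3]{EMilman}. The atoms of an isotropic measure, multiplied
by independent Gaussian coefficients, add up to a standard Gaussian
vector. Type and cotype 2 therefore compare the average of the norm over
any such measure with its Gaussian average. In \cite{EMilman}, this is
applied to John's measure on the contact points, where cotype 2 bounds
the Gaussian average from below. It is also applied to the uniform
measure on an isotropic body, where type 2 bounds the Gaussian average
from above.

We would like to play these two bounds against each other, and there are
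two obstacles. First, they hold in different positions of $K$. We
overcome this by maximizing the integral over $K$ of a Gaussian weight,
among all weights whose level sets are shaped like ellipsoids inscribed
in $K$. At the maximum, the covariance of the weighted measure on $K$ is
also the covariance of a measure on contact points. This position
combines John's with the maximal Gaussian measure position of Bobkov
(\cite{Bobkov}), and its analysis follows the variational approach of
\cite{GM}.

Second, we have no type 2. In its place we use log-concavity: if a body
supports an isotropic log-concave measure, then a standard Gaussian
vector is within distance $C \sqrt{n} \, e^{-ct^2}$ of its $t$-th
dilate, on average. Cotype 2 absorbs this error once
$t \simeq \sqrt{\log (3 C_2(X))}$, and this is the source of the square
root.

The last estimate is proved by Eldan's stochastic localization
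(\cite{Eldan}), with a capped control like the one in \cite{EMZ} and a
trace potential as in \cite{Guan}. It relies on a recent dimension-free
bound for third moments, quoted as Theorem \ref{thm:third} below.
Localization was first used to compare log-concave and Gaussian norms by
Eldan and Lehec (\cite{EL}). The optimal mean-width and mean-norm
estimates of Paouris and Pathak (\cite{PP}) and of Bizeul
(\cite{Bizeul}) are closely related, and we claim no novelty for the
technique of that step.

The Gaussian approximation is given in Section \ref{sec:gaussian}, and
the new position in Section \ref{sec:position}. Theorems 1, 1' and 2 are
proved in Section \ref{sec:upper}. Theorem 3 is proved in Section
\ref{sec:lower}, which does not depend on the preceding three sections.
Section \ref{sec:applications} contains some consequences for dual
spaces.

\section{Definitions and Notations} \label{sec:definitions}

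All convex bodies and ellipsoids are symmetric about the origin. For a
convex body $K \subset \Real^n$, we write $\norm{\cdot}_K$ for its norm,
$X_K$ for the corresponding normed space, $K^\circ$ for its polar, and
$h_K(x) = \max_{y \in K} \scalar{x,y}$ for its support function. The
Euclidean norm and unit ball are $\abs{\cdot}$ and $D_n$. We use the
elementary bounds
\begin{equation} \label{eq:ball}
2/\sqrt{n} \leq \Vol{D_n}^{1/n} \leq \sqrt{2 \pi e / n} .
\end{equation}
The letter $G$ stands for a standard Gaussian vector in $\Real^n$. A
probability measure is called isotropic if it is centered and has
identity covariance. We write $C,c$ for positive universal constants,
and $\simeq$ for equivalence up to such constants.

The Gaussian cotype-2 constant $C_2(X)$ is the least $\Lambda$ such that
\[
\sum_i \norm{x_i}^2 \leq \Lambda^2 \, \EE \Big\Vert \sum_i g_i x_i
\Big\Vert^2
\]
for all finite sequences $(x_i)$ in $X$, where the $g_i$ are independent
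standard Gaussian variables. Replacing them by independent random signs
$\eps_i$ defines $C_2^r(X)$. Conditioning on the values $\abs{g_i}$
shows that $C_2(X) \leq C_2^r(X)$.

For an operator $u : \ell_2^n \rightarrow X$, set
$\ell(u) = (\EE \norm{u G}^2)^{1/2}$. The approximation number $a_k(u)$
is the infimum of $\norm{u (\Id - P)}$ over orthogonal projections $P$
of rank less than $k$. The weak cotype-2 constant $wC_2(X)$ is the least
$W$ such that $\sqrt{k} \, a_k(u) \leq W \ell(u)$ for all $u$ and $k$.
One has $1 \leq wC_2(X) \leq C_2(X)$ (see \cite[Chapter 10]{Pisier}).

\medskip

We will need the following known results. The first was obtained by
Letwin (\cite{Letwin}) and by Bizeul (\cite{Bizeul}), building on the
work of Chen and Klartag (\cite{CK}). It is stated in this form in the
Introduction of \cite{BKL}. The value $8$ affects only our numerical
constants.

\begin{thm} \label{thm:third}
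For any isotropic log-concave random vector $\xi$ in $\Real^n$ and any
unit vector $v$:
\[
\norm{ \EE \big[ \scalar{\xi,v} \xi \otimes \xi \big] }_{HS}^2 \leq 8 .
\]
\end{thm}

\begin{thm}[Brascamp and Lieb \cite{BL}] \label{thm:BL}
A standard Gaussian vector conditioned to lie in a convex body has
covariance at most $\Id$.
\end{thm}

\begin{thm}[Low $M^*$ estimate \cite{PT}] \label{thm:lowM}
There is a universal $\kappa_0 \geq 1$ such that for any convex body
$L \subset \Real^n$ and integer $1 \leq k < n$, some subspace $E$ of
codimension $k$ satisfies
$L \cap E \subset \kappa_0 k^{-1/2} \, \EE h_L(G) \cdot D_n$.
\end{thm}

\begin{thm}[{Talagrand, see \cite[Theorem 4.15]{LT}}] \label{thm:Tal}
There is a universal $\kappa_1 \geq 1$ with the following property. If
$T \subset \Real^N$ satisfies
$\EE \sup_{t \in T} \abs{\sum_i \eps_i t_i} \leq 1$, then for any
$\tau > 0$, $T$ is covered by at most $\exp(\kappa_1^2 / \tau^2)$
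translates of $\kappa_1 B_1^N + \tau D_N$, where $B_1^N$ is the unit
ball of $\ell_1^N$.
\end{thm}

\begin{thm}[Vaaler \cite{Vaaler}] \label{thm:Vaaler}
Every $d$-dimensional central section of $[-1,1]^N$ has volume at least
$2^d$.
\end{thm}

\section{Log-Concave Measures and Gaussian Vectors} \label{sec:gaussian}

The following proposition is our substitute for the type-2 inequality.

\begin{prop} \label{prop:gaussian}
Let $\eta$ be an isotropic log-concave probability measure supported in
a convex body $K \subset \Real^n$, and let $t > 0$. Then there exist a
standard Gaussian vector $G$ and a random vector $V$ with values in
$tK$, on a common probability space, such that:
\[
\EE \abs{G - V}^2 \leq 2 n \, e^{-t^2/180} .
\]
\end{prop}

\begin{proof}
For $\theta \in \Real^n$ and a symmetric matrix $Q$, let
$\eta_{\theta,Q}$ be the probability measure proportional to
$\exp(\scalar{\theta,x} - \scalar{Qx,x}/2) \, d\eta(x)$. Its barycenter
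$a \in K$ and its positive-definite covariance $A$ depend smoothly on
$(\theta,Q)$. Put $u(\lambda) = \min(1/\lambda,2)$ and $U = u(A)$, and
note that
\begin{equation} \label{eq:u}
\lambda u(\lambda) = \min(1,2\lambda) \; , \qquad
\lambda u(\lambda)^2 \leq 2 \qquad \forall \lambda > 0 .
\end{equation}
Let $(B_s)$ be a standard Brownian motion in $\Real^n$, and solve
\[
d\theta_s = U_s \, dB_s + U_s^2 a_s \, ds \; , \qquad
dQ_s = U_s^2 \, ds \; , \qquad \theta_0 = 0 \; , \; Q_0 = 0 .
\]
The coefficients are bounded and locally Lipschitz, so a solution exists
for all times. Since $Q_s \geq 0$, the measure
$\eta_s = \eta_{\theta_s,Q_s}$ is log-concave. By It\^o's formula, its
density $p_s$ with respect to $\eta$ satisfies
$dp_s(x) = p_s(x) \scalar{x - a_s, U_s dB_s}$. Consequently
$da_s = A_s U_s \, dB_s$ and
\[
dA_s = \int (x-a_s) \otimes (x-a_s) \scalar{x - a_s, U_s dB_s}
d\eta_s(x) - A_s^2 U_s^2 \, ds ,
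\]
with $a_0 = 0$ and $A_0 = \Id$.

Let $N_s$ be the number of eigenvalues of $A_s$ smaller than $1/2$. By
(\ref{eq:u}), the matrix $\Id - A_s U_s$ has rank $N_s$ and norm at most
$1$. The It\^o isometry gives:
\begin{equation} \label{eq:isometry}
\EE \abs{B_s - a_s}^2 \leq \int_0^s \EE N_{s'} \, ds' .
\end{equation}

To estimate $N_s$, fix an integer $q \geq 1$ and let
$F(A) = \tr A^{-q}$. We compute the drift of $F(A_s)$ at a given time,
in an orthonormal basis of eigenvectors of $A_s$, with eigenvalues
$\lambda_1,\ldots,\lambda_n$. Let $\xi = A_s^{-1/2}(x - a_s)$ with $x$
distributed according to $\eta_s$, and let $S_{ijk}$ be the mean of
$\xi_i \xi_j \xi_k$. The tensor $S$ is symmetric, and by Theorem
\ref{thm:third}:
\begin{equation} \label{eq:S}
\sum_{j,k} S_{ijk}^2 \leq 8 \qquad \forall i .
\end{equation}
The coefficient of the $k$-th coordinate of $dB_s$ in $dA_s$ is the
matrix
\[
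(H_k)_{ij} = \sqrt{\lambda_i \lambda_j \lambda_k} \; u(\lambda_k) \,
S_{ijk} .
\]
For a symmetric matrix $H$, we have $DF[H] = -q \, \tr(A^{-q-1} H)$ and
\[
D^2F[H,H] = q \sum_{i,j} \frac{H_{ij}^2}{\lambda_i \lambda_j}
\sum_{l=0}^q \lambda_i^{-l} \lambda_j^{-(q-l)} .
\]
By the Arithmetic-Geometric means inequality, the inner sum is at most
$\frac{q+1}{2} (\lambda_i^{-q} + \lambda_j^{-q})$. Using (\ref{eq:u})
and (\ref{eq:S}), the second-order term in It\^o's formula is therefore
\[
\frac{1}{2} \sum_k D^2F[H_k,H_k] \leq \frac{q(q+1)}{2} \sum_{i,j,k}
S_{ijk}^2 \brac{\lambda_i^{-q} + \lambda_j^{-q}} \leq 8 q (q+1) F(A_s) .
\]
The first-order term is
\[
DF[-A_s^2 U_s^2] = q \sum_i \lambda_i^{-q} \cdot \lambda_i
u(\lambda_i)^2 \leq 2 q F(A_s) .
\]
The total drift is at most $18 q^2 F(A_s)$. Hence
$e^{-18 q^2 s} F(A_s)$ is a non-negative local supermartingale, and so a
supermartingale. Since $N_s \leq 2^{-q} F(A_s)$ and $F(A_0) = n$, we
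obtain
\[
\EE N_s \leq n \, 2^{-q} e^{18 q^2 s} ,
\]
and this holds trivially for $q = 0$ as well.

Now take $q = \lfloor t^2/60 \rfloor$. For $s \leq t^{-2}$ we have
$18 q^2 s \leq 0.3 \, q$, so
\[
\EE N_s \leq n e^{-q/3} \leq 2 n e^{-t^2/180} .
\]
Set $G = t B_{1/t^2}$ and $V = t a_{1/t^2} \in tK$. The assertion
follows from (\ref{eq:isometry}).
\end{proof}

\begin{cor} \label{cor:gaussian}
Let $K \supset D_n$ be a convex body and let $r > 0$. Let $Y$ be a
centered log-concave random vector with values in $K/r$, whose
covariance $A$ satisfies $0 < A \leq \Id$. Then for all $t > 0$:
\[
\brac{ \EE \Vert A^{1/2} G \Vert_K^2 }^{1/2} \leq \frac{t}{r} +
\sqrt{2n} \, e^{-t^2/360} .
\]
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:gaussian} to the law of $A^{-1/2} Y$ and the
body $A^{-1/2} K / r$. Then $\Vert A^{1/2} V \Vert_K \leq t/r$. Also
$\Vert A^{1/2} (G-V) \Vert_K \leq \abs{G-V}$, because $D_n \subset K$
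and $A \leq \Id$.
\end{proof}

\section{Combining an Extremal Position with Cotype 2}
\label{sec:position}

We first record the cotype half of
\cite[Lemma 3.1 and Proposition 3.2]{EMilman}, written for a general
covariance.

\begin{lem} \label{lem:Milman}
Let $A = \sum_{i=1}^m \lambda_i \, y_i \otimes y_i$ with
$\lambda_i > 0$. Then for any convex body $K$:
\[
\sum_{i=1}^m \lambda_i \norm{y_i}_K^2 \leq C_2(X_K)^2 \;
\EE \Vert A^{1/2} G \Vert_K^2 .
\]
\end{lem}

\begin{proof}
The centered Gaussian vector $\sum_i g_i \sqrt{\lambda_i} y_i$ has
covariance $A$, so it has the same law as $A^{1/2} G$. Apply the
definition of $C_2(X_K)$.
\end{proof}

For a convex body $K$ and $r > 0$, define:
\begin{equation} \label{eq:Phi}
\Phi_K(r) = \max_{\E \subset K} \int_K
\exp\brac{ - \frac{\norm{x}_\E^2}{2 r^2} } dx ,
\end{equation}
where $\E$ ranges over the ellipsoids contained in $K$. Extending the
integral to $\Real^n$, we see that:
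\begin{equation} \label{eq:whole}
\int_K \exp\brac{ - \frac{\norm{x}_\E^2}{2 r^2} } dx \leq
(2 \pi r^2)^{n/2} \, \frac{\Vol{\E}}{\Vol{D_n}} .
\end{equation}
In particular the integral tends to $0$ when $\E$ degenerates, so the
maximum is attained by compactness.

\medskip
\noindent\textbf{Definition.} We say that $K$ is in
\emph{$r$-position} if $D_n \subset K$ and the maximum in (\ref{eq:Phi})
is attained at $\E = D_n$. In that case, $Y$ denotes a standard Gaussian
vector conditioned to lie in $K/r$, $A$ denotes its covariance, and
\[
\alpha = \frac{\tr A}{n} = \frac{\EE \abs{Y}^2}{n} .
\]

\medskip
Any linear map which sends a maximizer in (\ref{eq:Phi}) to $D_n$ puts
$K$ in $r$-position. By Theorem \ref{thm:BL}, $0 < A \leq \Id$ and
$0 < \alpha \leq 1$.

\begin{lem} \label{lem:contact}
If $K$ is in $r$-position, then there exist points
$y_1,\ldots,y_m \in K^\circ \cap S^{n-1}$ and scalars $\lambda_i > 0$
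such that:
\[
A = \sum_{i=1}^m \lambda_i \, y_i \otimes y_i .
\]
In particular, $\sum_i \lambda_i = \alpha n$ and $\norm{y_i}_K = 1$.
\end{lem}

\begin{proof}
Let $\Gamma = K^\circ \cap S^{n-1}$. The matrices $y \otimes y$ with
$y \in \Gamma$ form a compact set and have trace $1$, so the convex cone
which they generate is closed (it is $\set{0}$ if $\Gamma$ is empty).
Suppose that $A$ is not in this cone. By separation, there is a
symmetric matrix $S$ with $\tr(SA) > 0$ and $\scalar{Sy,y} \leq 0$ on
$\Gamma$. After subtracting a small multiple of $\Id$ from $S$, we may
assume that $\tr(SA) > 0$ and $\scalar{Sy,y} < 0$ on $\Gamma$.

The ellipsoid $\E_s = (\Id + s S)^{1/2} D_n$ is contained in $K$ exactly
when $\abs{y}^2 + s \scalar{Sy,y} \leq 1$ for all $y \in K^\circ$. This
holds for all small $s > 0$. Indeed, $K^\circ \subset D_n$, we have
$\scalar{Sy,y} < 0$ in a neighborhood of $\Gamma$, and $\abs{y}$ is
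bounded away from $1$ on the rest of $K^\circ$. On the other hand:
\[
\frac{d}{ds} \bigg|_{s=0} \log \int_K
\exp\brac{ - \frac{\scalar{(\Id + sS)^{-1} x,x}}{2 r^2} } dx
= \frac{1}{2} \tr(SA) > 0 .
\]
This contradicts the maximality of $D_n$, and proves the representation.

Taking traces gives $\sum_i \lambda_i = \alpha n$. Finally,
$1 = \scalar{y_i,y_i} \leq \norm{y_i}_K \leq \abs{y_i} = 1$.
\end{proof}

The Gaussian vector $A^{1/2} G$ may now be estimated from below through
the contact points, and from above through $Y$. The resulting inequality
is the main step of the paper.

\begin{prop} \label{prop:main}
Let $K \subset \Real^n$ be in $r$-position, and write
$\Lambda = C_2(X_K)$ and $W = wC_2(X_K)$. Then:
\begin{align}
\label{eq:main}
r \sqrt{n} & \leq 40 \, \Lambda
\sqrt{ \frac{\log (3 \Lambda / \alpha)}{\alpha} } , \\
\label{eq:main-weak}
r \sqrt{n} & \leq 110 \, W \, \frac{\sqrt{\log (3W)}}{\alpha^2} .
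\end{align}
\end{prop}

\begin{proof}
Lemmas \ref{lem:Milman} and \ref{lem:contact}, followed by Corollary
\ref{cor:gaussian}, give for every $t > 0$:
\[
\sqrt{\alpha n} \leq \Lambda \brac{ \EE \Vert A^{1/2} G \Vert_K^2 }^{1/2}
\leq \frac{\Lambda t}{r} + \Lambda \sqrt{2n} \, e^{-t^2/360} .
\]
Choose $t^2 = 360 \log (3 \Lambda / \sqrt{\alpha})$. The last term is
then at most $\frac{1}{2} \sqrt{\alpha n}$, so
$r \sqrt{n} \leq 2 \Lambda t / \sqrt{\alpha}$. This implies
(\ref{eq:main}).

For (\ref{eq:main-weak}), consider $u = A^{1/2} : \ell_2^n \rightarrow
X_K$ and $k = \lceil \alpha^2 n / 2 \rceil$. Let $P$ be an orthogonal
projection of rank less than $k$. Since $y_i \in K^\circ$, we have
$\norm{u (\Id - P)} \geq \abs{(\Id - P) A^{1/2} y_i}$ for each $i$.
Square this and sum with the weights $\lambda_i$. Using $A \leq \Id$ and
$\tr A^2 \geq \alpha^2 n$, we get:
\[
\alpha n \norm{u (\Id - P)}^2 \geq \tr \brac{ (\Id - P) A^2 }
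\geq \alpha^2 n - (k-1) \geq \frac{\alpha^2 n}{2} .
\]
Thus $a_k(u) \geq \sqrt{\alpha/2}$, and by Corollary \ref{cor:gaussian}:
\[
\frac{1}{2} \alpha^{3/2} \sqrt{n} \leq \sqrt{k} \, a_k(u) \leq W \ell(u)
\leq \frac{W t}{r} + W \sqrt{2n} \, e^{-t^2/360} .
\]
With $t^2 = 360 \log (6 W \alpha^{-3/2})$, the last term is at most
$\frac{1}{4} \alpha^{3/2} \sqrt{n}$, so
$r \sqrt{n} \leq 4 W t \alpha^{-3/2}$. It remains to note that
\[
\log (6 W \alpha^{-3/2}) \leq 2 \log(3W) \brac{1 + \log (1/\alpha)}
\leq 2 \log(3W) / \alpha . \qedhere
\]
\end{proof}

\section{Volume Ratio and Euclidean Sections} \label{sec:upper}

Proposition \ref{prop:main} says that $\alpha$ is small once $r$ is
large. Since $\alpha n$ is the logarithmic derivative of $\Phi_K$, this
limits the volume of $K$.

\begin{lem} \label{lem:integrate}
Let $K \subset \Real^n$ be a convex body and let $r_0, \beta > 0$.
Suppose that for every $r \geq r_0$, every linear image of $K$ in
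$r$-position satisfies $\alpha \leq (r_0/r)^\beta$. Then:
\[
\vr(K) \leq \sqrt{\pi/2} \; e^{1/\beta} \, r_0 \sqrt{n} .
\]
\end{lem}

\begin{proof}
For an ellipsoid $\E \subset K$ and $s \in \Real$, let
\[
f_\E(s) = \log \int_K \exp \brac{ - e^{-2s} \norm{x}_\E^2 / 2 } dx .
\]
Write $r = e^s$ and $\E = T(D_n)$. Then $f_\E'(s)$ is the mean squared
Euclidean norm of a standard Gaussian vector conditioned to lie in
$T^{-1}(K)/r$. By Theorem \ref{thm:BL}, $0 \leq f_\E' \leq n$. Hence the
function
\[
f(s) = \log \Phi_K(e^s) = \max_{\E \subset K} f_\E(s)
\]
is Lipschitz.

Suppose that $f$ is differentiable at $s \geq \log r_0$, and let $\E$ be
a maximizer for this $s$. The function $f - f_\E$ is non-negative and
vanishes at $s$, so
\[
f'(s) = f_\E'(s) = \alpha n \leq n (r_0 e^{-s})^\beta .
\]
Clearly $\Phi_K(r) \rightarrow \Vol{K}$ as $r \rightarrow \infty$.
Integrating the last inequality gives
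$\Vol{K} \leq e^{n/\beta} \Phi_K(r_0)$. If $\E \subset K$ is a maximizer
for $r_0$, then (\ref{eq:whole}) and (\ref{eq:ball}) yield:
\[
\brac{\frac{\Vol{K}}{\Vol{\E}}}^{1/n} \leq
\frac{e^{1/\beta} \sqrt{2\pi} \, r_0}{\Vol{D_n}^{1/n}} \leq
\sqrt{\pi/2} \; e^{1/\beta} \, r_0 \sqrt{n} . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems 1 and 1']
The constants $\Lambda = C_2(X)$ and $W = wC_2(X)$ are the same for all
linear images of the unit ball. Since $\log (3\Lambda) \geq 1$, we have
\[
\log (3 \Lambda / \alpha) \leq \log (3\Lambda) \brac{1 + \log(1/\alpha)}
\leq \log (3 \Lambda) / \alpha .
\]
By (\ref{eq:main}), Lemma \ref{lem:integrate} applies with $\beta = 1$
and $r_0 \sqrt{n} = 40 \Lambda \sqrt{\log (3\Lambda)}$. As
$40 e \sqrt{\pi/2} < 140$, this proves Theorem 1.

By (\ref{eq:main-weak}), the lemma also applies with $\beta = 1/2$ and
$r_0 \sqrt{n} = 110 \, W \sqrt{\log (3W)}$, which proves Theorem 1'.
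\end{proof}

For Theorem 2 we use a single value of $r$. The next lemma converts the
smallness of $\alpha$ into a bound on mean width.

\begin{lem} \label{lem:width}
Let $M \subset \Real^n$ be a convex body and let
$\theta \in [1/n,1/2]$. Suppose that a standard Gaussian vector $Y$
conditioned to lie in $M$ satisfies $\EE \abs{Y}^2 \leq \theta^2 n$.
Then $L = M \cap \sqrt{n} D_n$ satisfies:
\[
\EE h_L(G) \leq 9 \sqrt{\theta} \, n .
\]
\end{lem}

\begin{proof}
Let $\nu$ be the law of $Y$. For $y \in M$ and $z \in L$, the point
$(1-\theta) y + \theta z$ lies in $M$, and its squared norm is at most
$\abs{y}^2 + \theta n$. Changing variables, we see that for any Borel
set $S \subset M$:
\begin{equation} \label{eq:shift}
\nu \big( (1-\theta) S + \theta z \big) \geq
(1-\theta)^n e^{-\theta n / 2} \nu(S) \geq e^{-3 \theta n} \nu(S) .
\end{equation}

Fix $g \in \Real^n$, choose $z \in L$ with $\scalar{g,z} = h_L(g)$, and
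take
\[
S = \set{ y \in M \; ; \; \abs{y} \leq 2 \theta \sqrt{n} \; , \;
\scalar{g,y} \geq 0 } .
\]
By Markov's inequality and symmetry,
$\nu(S) \geq 3/8 \geq e^{-\theta n}$. Every point $w$ of
$(1-\theta) S + \theta z$ satisfies $\abs{w} \leq 3 \theta \sqrt{n}$ and
$\scalar{g,w} \geq \theta h_L(g)$. Hence (\ref{eq:shift}) implies:
\[
\int_{\abs{w} \leq 3 \theta \sqrt{n}} e^{\scalar{g,w} / \sqrt{\theta}}
\, d\nu(w) \geq e^{-4 \theta n} \, e^{\sqrt{\theta} \, h_L(g)} .
\]
Now substitute $g = G$ and take expectations. The left-hand side has
expectation at most $e^{9 \theta n / 2}$. Applying Jensen's inequality
on the right, we conclude that
$\sqrt{\theta} \, \EE h_L(G) \leq \frac{17}{2} \theta n$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $\Lambda = C_2(X)$ and $\theta = \delta / (200 \kappa_0^2)$, with
$\kappa_0$ as in Theorem \ref{thm:lowM}. If $\theta < 1/n$, then John's
theorem gives $d_X \leq \sqrt{n} \leq C / \sqrt{\delta}$, and we may
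take $E = X$. So assume that $\theta \geq 1/n$. Define $r$ by
\[
r \sqrt{n} = \frac{40 \Lambda}{\theta}
\sqrt{\log (3 \Lambda / \theta^2)} ,
\]
and put the unit ball $K$ of $X$ in $r$-position. The right-hand side of
(\ref{eq:main}) is strictly decreasing in $\alpha$, so necessarily
$\alpha \leq \theta^2$.

Apply Lemma \ref{lem:width} to $M = K/r$, and then Theorem
\ref{thm:lowM} to $L = M \cap \sqrt{n} D_n$ with
$k = \lfloor \delta n \rfloor \geq \delta n / 2$. We obtain a subspace
$E$ of codimension $k$ such that $L \cap E$ is contained in the
Euclidean ball of radius
\[
\frac{9 \kappa_0 \sqrt{\theta} \, n}{\sqrt{\delta n / 2}}
= 0.9 \sqrt{n} .
\]
Since $M$ is convex, it follows that $M \cap E \subset \sqrt{n} D_n$.
Therefore
\[
D_n \cap E \subset K \cap E \subset r \sqrt{n} \, D_n ,
\]
and $d_E \leq r \sqrt{n} \leq C \delta^{-1} \Lambda
\sqrt{\log (3 \Lambda / \delta)}$.
\end{proof}

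\section{The Intersection of Two Cubes} \label{sec:lower}

The Rademacher cotype-2 constant of $\ell_\infty^m$ is as large as
$\sqrt{m}$ because random signs, unlike Gaussian variables, do not
increase the norm of a vector of coefficients. We remove this advantage
by intersecting the cube with a rotated copy of itself, which changes
the volume-ratio by a constant factor only.

Let $H = H_m$ be the $m \times m$ Hartley matrix:
\[
H_{jl} = \frac{\cos(2 \pi j l / m) + \sin(2 \pi j l / m)}{\sqrt{m}} .
\]
It is symmetric and orthogonal, and $\abs{H_{jl}} \leq \sqrt{2/m}$. Let
$X_m$ denote $\Real^m$ equipped with the norm
\[
\norm{x}_{X_m} = \max \brac{ \norm{x}_\infty , \norm{Hx}_\infty } .
\]

\begin{prop} \label{prop:cotype}
There is a universal $\kappa_2 \geq 1$ such that for all $m \geq 1$:
\[
C_2^r(X_m) \leq \kappa_2 \sqrt{\frac{m}{\log (1+m)}} .
\]
\end{prop}

\begin{proof}
We may assume that $m \geq 2$. Let $x_1,\ldots,x_N \in \Real^m$ satisfy
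\begin{equation} \label{eq:normalization}
\EE \Big\Vert \sum_{i=1}^N \eps_i x_i \Big\Vert_{X_m}^2 \leq 1 .
\end{equation}
As $H^2 = \Id$, the map $H$ is an isometry of $X_m$, so the vectors
$Hx_i$ satisfy (\ref{eq:normalization}) too. It is therefore enough to
show that
\[
\Sigma := \sum_{i=1}^N \norm{x_i}_\infty^2 \leq \frac{C m}{\log m} .
\]

Let $w_i$ be obtained from $x_i$ by keeping one coordinate of largest
absolute value and setting the others to zero. Let $M$ and $D$ be the
$N \times m$ matrices whose rows are the vectors $Hx_i$ and $Hw_i$,
respectively. With respect to the Hilbert--Schmidt inner product:
\[
\scalar{M,D} = \sum_i \scalar{x_i,w_i} = \Sigma \; , \qquad
\norm{D}_{HS}^2 = \Sigma .
\]
By (\ref{eq:normalization}), $\sum_i x_i(j)^2 \leq 1$ for each
coordinate $j$. Thus the diagonal matrix $\sum_i w_i \otimes w_i$ is at
most $\Id$, and each $w_i$ is a coordinate vector of length at most $1$.
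It follows that:
\[
\norm{D}_{op} \leq 1 \; , \qquad
\max_{i,l} \abs{D_{il}} \leq \sqrt{2/m} .
\]

Let $t_1,\ldots,t_m \in \Real^N$ be the columns of $M$. By
(\ref{eq:normalization}) again, $\abs{t_l} \leq 1$ for each $l$, and
$\EE \max_l \abs{\scalar{\eps,t_l}} \leq 1$. Apply Theorem \ref{thm:Tal}
with $\tau = \kappa_1 \sqrt{2 / \log m}$. The columns are then covered
by at most $\sqrt{m}$ translates of $\kappa_1 B_1^N + \tau D_N$. Choose
a representative column in each translate which contains one. This gives
a decomposition
\[
M = R + M_1 + M_2 ,
\]
in which every column of $R$ is a representative, every column of $M_1$
has $\ell_1$-norm at most $2 \kappa_1$, and every column of $M_2$ has
Euclidean norm at most $2 \tau$.

The matrix $R$ has rank at most $\sqrt{m}$ and
$\norm{R}_{HS} \leq \sqrt{m}$, so its nuclear norm is at most $m^{3/4}$.
We pair each of the three terms with $D$, using in turn its operator
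norm, its largest entry, and its Hilbert--Schmidt norm:
\[
\Sigma = \scalar{M,D} \leq m^{3/4} + 2 \kappa_1 m \sqrt{2/m}
+ 2 \tau \sqrt{m} \sqrt{\Sigma} .
\]
The last term is at most $\Sigma/2 + 2 \tau^2 m$. Hence:
\[
\Sigma \leq 2 m^{3/4} + 4 \kappa_1 \sqrt{2m} +
\frac{8 \kappa_1^2 m}{\log m} \leq \frac{C m}{\log m} . \qedhere
\]
\end{proof}

\begin{lem} \label{lem:sum}
Let $n = m_1 + \ldots + m_p$ with all $m_i \geq m$, and let $X$ be the
$\ell_2$-sum of the spaces $X_{m_1},\ldots,X_{m_p}$. Then every subspace
$E \subset X$ with $\dim E \geq n/2$ satisfies
$\vr(E) \geq \sqrt{m}/6$.
\end{lem}

\begin{proof}
Let $K \subset \Real^n$ be the unit ball of $X$, let $d = \dim E$, and
let $O$ be the block-diagonal orthogonal matrix with blocks $H_{m_i}$.
Since $p \leq n/m$:
\[
\sqrt{m/n} \; K_0 \subset K \subset [-1,1]^n \; , \qquad
K_0 = \set{ x \; ; \; \norm{x}_\infty \leq 1 \; , \;
\norm{Ox}_\infty \leq 1 } .
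\]
The Euclidean isometry $x \mapsto (x,Ox)/\sqrt{2}$ maps $K_0 \cap E$
onto a $d$-dimensional central section of $[-1,1]^{2n} / \sqrt{2}$. By
Theorem \ref{thm:Vaaler}:
\[
\Vol{K \cap E}^{1/d} \geq \sqrt{2m/n} .
\]

Now let $\E = Q^{1/2} (D_n \cap E)$ be an ellipsoid contained in
$K \cap E$, where $Q$ is a positive operator on $E$. Let $P$ be the
orthogonal projection onto $E$. The inclusion $\E \subset [-1,1]^n$
means that $\scalar{Q P e_j, P e_j} \leq 1$ for each coordinate vector
$e_j$. Summing over $j$ gives $\tr Q \leq n$, so
$(\det Q)^{1/d} \leq n/d \leq 2$. By (\ref{eq:ball}):
\[
\Vol{\E}^{1/d} \leq \sqrt{2} \sqrt{2 \pi e / d}
\leq \sqrt{8 \pi e / n} .
\]
Therefore $\vr(E) \geq \sqrt{m / (4 \pi e)} \geq \sqrt{m}/6$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
The inequality $d_E \geq \vr(E)$ is immediate from the definitions. Put
$b = \kappa_2^{-2} \Lambda^2 \log \Lambda$, and fix a universal
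$\Lambda_0 \geq 3$ such that $b \geq \Lambda$ whenever
$\Lambda \geq \Lambda_0$. If $\Lambda < \Lambda_0$, the space
$X = \ell_2^n$ has the required properties, provided that $c$ is small
enough.

Otherwise, let $m = \min(n, \lfloor b/2 \rfloor)$. Write
$n = m_1 + \ldots + m_p$ with $m \leq m_i < 2m$, and let $X$ be the
$\ell_2$-sum of the spaces $X_{m_i}$. The Rademacher cotype-2 constant
of an $\ell_2$-sum is the maximum of those of the summands. The function
$x / \log(1+x)$ is increasing and $m_i \leq b$, so by Proposition
\ref{prop:cotype}:
\[
C_2^r(X)^2 \leq \kappa_2^2 \, \frac{b}{\log (1+b)} \leq
\kappa_2^2 \, \frac{b}{\log \Lambda} = \Lambda^2 .
\]
Since $m \simeq \min(n, \Lambda^2 \log (3\Lambda))$, Lemma \ref{lem:sum}
completes the proof.
\end{proof}

\section{Applications} \label{sec:applications}

The outer volume-ratio $\ovr(K)$ is the minimum of
$(\Vol{\E}/\Vol{K})^{1/n}$ over all ellipsoids $\E \supset K$. The
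Blaschke--Santal\'o inequality and its reverse form (\cite{BM}) give
$\ovr(K) \simeq \vr(K^\circ)$. Moreover, the quotients of a space are
the duals of the subspaces of its dual. Theorems 1, 2 and 3 therefore
have the following dual form, which sharpens the bound on the outer
volume-ratio used in \cite[Section 3]{EMilman}.

\begin{cor} \label{cor:dual}
Let $K \subset \Real^n$ be a convex body, and let
$\Lambda = C_2(X_K^*)$. Then
$\ovr(K) \leq C \Lambda \sqrt{\log (3\Lambda)}$, and $X_K$ has a
quotient of dimension at least $n/2$ whose distance from Euclidean space
is at most $C \Lambda \sqrt{\log (3\Lambda)}$. Both estimates are of
optimal order.
\end{cor}

For two convex bodies in $\Real^n$, let $\vr(K,L)$ be the infimum of
$(\Vol{K}/\Vol{T(L)})^{1/n}$ over all invertible linear maps $T$ with
$T(L) \subset K$. Passing through an intermediate ellipsoid gives
$\vr(K,L) \leq \vr(K) \, \ovr(L)$, and so:

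\begin{cor}
Let $\Lambda = C_2(X_K)$ and $\Lambda' = C_2(X_L^*)$. Then:
\[
\vr(K,L) \leq C \Lambda \Lambda'
\sqrt{\log (3\Lambda) \log (3\Lambda')} .
\]
\end{cor}

\begin{rem}
We have not found the optimal joint dependence on $\delta$ and $C_2(X)$
in Theorem 2. For $\ell_1^n$, the Garnaev--Gluskin theorem (\cite{GG})
provides subspaces of codimension $\delta n$ at distance at most
$C \sqrt{\delta^{-1} \log (2/\delta)}$ from Euclidean space. It is
natural to ask whether, in general, the factor $1/\delta$ in Theorem 2
may be replaced by $1/\sqrt{\delta}$.
\end{rem}

\end{document}
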